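# Vector space Ramsey numbers over $\mathbb F_2$ and $\mathbb F_3$ are not of tower type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_q(t;r)$ be the least $n$ such that every $r$-colouring of the one-dimensional subspaces of $\mathbb F_q^n$ has a monochromatic $t$-dimensional subspace. The known upper bounds are towers whose height grows with $t$, even for $q=r=2$. For $q\in\{2,3\}$ we prove a bound whose height is an absolute constant. The main step is an explicit local inverse theorem for the Gowers norms of all orders.

## 1. Introduction

The numbers $R_q(t;r)$ are finite by the Graham–Leeb–Rothschild theorem [8]. The case $q=2$ is the finite sums theorem in $\mathbb F_2^n$. A random colouring gives $R_q(t;r)=\Omega(q^t/t)$, but the known upper bounds are far larger.

- Taylor's 1981 bound for the disjoint unions theorem [16] bounds $R_2(t;r)$ by a tower of height linear in $rt$.
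- Frederickson and Yepremyan [5] improved the bounds for $q=2$ and $q=3$. Their towers still have height linear in $t$, even for two colours.
- A 2026 preprint [10] gives a new bound for $R_2(t;r)$ in terms of hypergraph Ramsey numbers.

Polynomial bounds are known in the two-colour binary off-diagonal problem when one of the target dimensions is $2$ [9]. To my knowledge, no bound of fixed tower height was known for $R_2(t;2)$. We prove one, for any number of colours.

**Theorem 1.** For $q\in\{2,3\}$ and all $t,r\ge2$,
$$R_q(t;r)\le 2^{2^{2^{r^{2^{10t}}}}}.$$

So the growth is not of tower type. The exact order of growth, and the case $q\ge4$, are not determined here.

The main ingredient is the following theorem. A *flat* is an affine subspace.

**Theorem 2.** Let $q\in\{2,3\}$ and $k\ge2$. Let $\lambda\ge500\cdot4^{2^k}$ be an integer, and let $n\ge2^{\lambda^{3^{k-1}}}$. For every $f:\mathbb F_q^n\to[-1,1]$ there are disjoint flats $S$ of dimension $2^\lambda$, covering all but at most a proportion $2^{-\lambda}$ of $\mathbb F_q^n$, such that
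$$q^{-n}\sum_S\Big|\sum_{x\in S}f(x)\Big|\ \ge\ \|f\|_{U^k}^{2^k}-2^{1-\lambda}.$$

This is an analogue of Gowers's local inverse theorem in $\mathbb Z_N$ [6, Theorem 18.1]. The inverse theorem of Tao and Ziegler [15] is qualitative. That of Gowers and Milićević [7] needs high characteristic and loses a number of exponentials that depends on $k$. Our proof uses no inverse theorem and no polynomial phases.

### Method and credits

There is a parallel with Barber's analysis of the Namer–Claimer game [1]. He sorts the sides of a Hilbert cube by scale. Sides on separated scales are handled by a random argument, sides on a common scale by a second strategy, and the two strategies combine at only multiplicative cost.

Section 5 has a similar structure. We seek generators $y_j+h_j$, where the $y_j$ are chosen at random on separated scales and the $h_j$ lie on one common scale. The numbers of refinement steps needed at the different scales multiply. We measure progress by the maximal translate density, as in Shkredov [13], Chapman–Prendiville [3] and Sanders [11]. The last two papers work in the integers, where Gowers's theorem is available.

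The common scale is the hard part. Flats in $\mathbb F_2^n$ are exactly the non-degenerate Hilbert cubes. Barber's first-moment calculation shows that a random set contains none of dimension much above $\log n$, so each passage to a monochromatic flat costs an exponential. We instead find flats on which a *dual function* is nearly constant.

Section 3 shows that there are few dual functions, up to $L^2$ error. Bhattacharyya and Gopi [2] obtained related bounds from the inverse theorem. Our proof is a direct recursion on the dimension, using a boosting argument as in [17]. Section 4 then builds the flats one direction at a time, with each direction in its own block of coordinates. This borrows from Shelah's proof of the Hales–Jewett theorem [12] and from the almost periodicity of dual functions in [14].

## 2. Preliminaries

Throughout, $\mathbb F=\mathbb F_q$ with $q\in\{2,3\}$, vector spaces are finite, and logarithms are to base $2$. Functions are real-valued. Inner products and $L^p$ norms use the uniform probability measure. For $f:V\to\mathbb R$ put
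$$\mathcal D_mf(x)=\mathbb E_{h\in V^m}\prod_{\omega\in\{0,1\}^m\setminus\{0\}}f(x+\omega\cdot h),\qquad \|f\|_{U^m}^{2^m}=\langle f,\mathcal D_mf\rangle .$$

We use two known facts.

**(A)** If each $b_i:V^m\to[-1,1]$ is independent of the $i$th variable, then
$$\Big|\mathbb E_{x_1,\dots,x_m}f(x_1+\dots+x_m)\prod_{i=1}^m b_i(x_1,\dots,x_m)\Big|\le\|f\|_{U^m}.$$
This is the standard consequence of $m$ applications of the Cauchy–Schwarz inequality.

**(B)** A subset of $\mathbb F^e$ containing no affine line has density at most $3\cdot2^{-e/10}$. For $q=2$ such a set has at most one point. For $q=3$ it has at most $3(2.756)^e$ points, by Ellenberg and Gijswijt [4].

For $m\ge2$, let $K_m(V)$ be the set of $g:V\to\mathbb R$ such that $g(x_1+\dots+x_m)$ is a convex combination of products $b_1\cdots b_m$ as in (A). This is a compact convex set of functions bounded by $1$.

If $g\in K_m(V)$ and $\phi:V'\to V$ is affine, then $g\circ\phi\in K_m(V')$, by substitution. Hence $K_m(S)$ makes sense for any flat $S$, and these classes are preserved by restriction. By (A),
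$$|\langle f,g\rangle|\le\|f\|_{U^m}\qquad(g\in K_m(V)).\tag{1}$$

**Lemma 3.** For $1\le i\le m$, let $f_i:V\to[-1,1]$, let $A_i:V\to V$ be linear, and let $\omega_i\in\{0,1\}^s\setminus\{0\}$. Then
$$g(x)=\mathbb E_{h\in V^s}\prod_{i=1}^m f_i(A_ix+\omega_i\cdot h)$$
belongs to $K_m(V)$.

*Proof.* For each $i$, choose a position $j(i)$ at which $\omega_i$ equals $1$. Put $x=x_1+\dots+x_m$ and replace $h_j$ by $h_j-\sum_{i:j(i)=j}A_ix_i$. For each fixed $h$, the $i$th factor is now independent of $x_i$. ∎

## 3. There are few dual functions

Let $H_m(d,\varepsilon)$ be the logarithm of the least size of an *$\varepsilon$-net* of $K_m(\mathbb F^d)$. This means a subset of $K_m(\mathbb F^d)$ that contains a function within $L^2$ distance $\varepsilon$ of each member.

**Theorem 4.** If $m\ge2$ and $X\ge\max(d,4)$ is an integer, then
$$H_m(d,1/X)\le2^{50\cdot4^m(\log X)^2}.$$

Write $M=2^m$. The important feature of the following recursion is that the error $\varepsilon$ is not multiplied by any constant.

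**Lemma 5.** Suppose $X\ge4$ and $d\ge12M\log X$, and put $e=\lfloor d/(2M)\rfloor$. For every $\varepsilon>0$,
$$H_m(d,\varepsilon+X^{-2})\le MX^{10M}\big(H_m(d-e,\varepsilon)+5d^2\big).$$

*Proof.* Put $V=\mathbb F^d$, $H=H_m(d-e,\varepsilon)$ and $\gamma=X^{-5M}$. For each flat $S$ of codimension $e$, fix an $\varepsilon$-net $\mathcal N_S\subseteq K_m(S)$ of size $2^H$.

*Step 1: subspaces in general position.* Choose independent uniformly random subspaces $W_\omega\le V$ of codimension $e$, one for each $\omega\in\{0,1\}^m\setminus\{0\}$. Call the tuple *generic* if the map $V\to\prod_\omega V/W_\omega$ is surjective.

A list of $(M-1)e\le d/2$ random linear functionals is dependent with probability at most $q^{-d/2}$. Conditioning each group of $e$ functionals to be independent can only reduce this probability. So the tuple fails to be generic with probability at most $2^{-d/2}\le\gamma/2$.

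For each generic tuple, use surjectivity to fix linear maps $L_1,\dots,L_m:V\to V$ such that, modulo $W_\omega$,
$$L_ix\equiv\begin{cases}-x&\text{if $i$ is the first position with }\omega_i=1,\\0&\text{otherwise.}\end{cases}$$
Write $Lx=(L_1x,\dots,L_mx)$. Then for every $h\in V^m$,
$$x+\omega\cdot(h+Lx)\in\omega\cdot h+W_\omega\qquad\text{for all }x\in V.\tag{2}$$

*Step 2: averaging the local approximations.* Let $g\in K_m(V)$. For a subspace $W$ of codimension $e$, define $g_W$ on each coset $S$ of $W$ to be a member of $\mathcal N_S$ nearest to $g|_S$. Then $\|g_W-g\|_2\le\varepsilon$. Hence $\bar g=\mathbb E_Wg_W$ satisfies
$$|\bar g|\le1,\qquad\|\bar g-g\|_2\le\varepsilon .$$

*Step 3: a short description of $\bar g$ in the $U^m$ norm.* Start with $u=0$. Given $u:V\to[-1,1]$, put $f=(\bar g-u)/2$ and $f_W=(g_W-u)/2$. Stop if $\|f\|_{U^m}\le X^{-5}$.

Otherwise, since $f=\mathbb E_Wf_W$ and the $W_\omega$ are independent,
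$$\gamma<\langle f,\mathcal D_mf\rangle=\mathbb E_{(W_\omega)}\,\mathbb E_{x,h}\,f(x)\prod_{\omega\ne0}f_{W_\omega}(x+\omega\cdot h).$$
The inner average is therefore at least $\gamma/2$ for some generic tuple. Replace $h$ by $h+Lx$, and then fix $h$ by averaging. This gives $\langle f,b\rangle\ge\gamma/2$, where
$$b(x)=\prod_{\omega\ne0}f_{W_\omega}\big(x+\omega\cdot(h+Lx)\big).$$
Replace $u$ by $u+\gamma b$, truncated pointwise to $[-1,1]$. Since $|b|\le1$ and $\langle\bar g-u,b\rangle\ge\gamma$, this reduces $\|\bar g-u\|_2^2$ by at least $\gamma^2$. The process therefore stops after at most $\gamma^{-2}$ updates.

By (2), the function $b$ involves $g_{W_\omega}$ on only one coset of $W_\omega$. So, given $u$, it is determined by the tuple $(W_\omega)$, by $h$, and by one net element for each $\omega$. Including the option of stopping, each step has at most
$$1+(q^{d^2+d}2^H)^M\le2^{M(H+5d^2)}$$
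outcomes. The final $u$ thus lies in a set $\mathcal U$, independent of $g$, with
$$\log|\mathcal U|\le MX^{10M}(H+5d^2).$$

*Step 4: returning to $L^2$.* Let $\Pi$ be the nearest-point projection from $L^2(V)$ onto $K_m(V)$. As for any closed convex set,
$$\|\Pi v-\Pi w\|_2^2\le\langle v-w,\Pi v-\Pi w\rangle .$$
In particular $\Pi$ is $1$-Lipschitz. Since $\Pi g=g$, we get $\|\Pi\bar g-g\|_2\le\varepsilon$. The same inequality and (1) give
$$\|\Pi\bar g-\Pi u\|_2^2\le2\|\bar g-u\|_{U^m}\le4X^{-5}\le X^{-4}.$$
Hence $\Pi(\mathcal U)$ is an $(\varepsilon+X^{-2})$-net. ∎

*Proof of Theorem 4.* First suppose $d<12M\log X$, so that $q^d\le X^{24M}$. Divide $[-1,1]^{\mathbb F^d}$ into boxes of side $X^{-2}$, and choose a member of $K_m$ from each box that contains one. This gives
$$H_m(d,X^{-2})\le X^{24M}\log(2X^2)\le X^{25M}.$$

In general, apply Lemma 5 repeatedly until the dimension falls below $12M\log X$. Each application multiplies the dimension by at most $1-1/(4M)$ and leaves it positive. So the number $J$ of applications satisfies $J\le4M\log X$ and $J+1\le X$.

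The total error is at most $(J+1)X^{-2}\le1/X$. Starting from the bound $X^{25M}$, each application multiplies our bound by at most $2MX^{10M}\le X^{11M}$. Therefore
$$H_m(d,1/X)\le X^{25M+44M^2\log X}\le X^{50M^2\log X}.\qquad∎$$

## 4. Flats on which a dual function is nearly constant

Fix $k\ge2$, and put $m=2^k$ and $G=\mathbb F^n$. For $0\le c\le n$, let $G_{>c}$ be the subspace of vectors whose first $c$ coordinates vanish.

For $1\le s\le k$, say that $g$ has *type $(s,c)$* if
$$g(x)=\mathbb E_{h\in G^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\ \prod_{l=1}^{2^{k-s}}f_{\omega,l}(A_lx+\omega\cdot h),$$
where $|f_{\omega,l}|\le1$ and each $A_l:G\to G$ is linear and is the identity on $G_{>c}$. We record three observations.

- If $|f|\le1$, then $\mathcal D_kf$ has type $(k,0)$.
- A function of any type lies in $K_m(G)$. This follows from Lemma 3, after padding with factors equal to $1$.
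- A function of type $(1,c)$ depends only on the first $c$ coordinates, because a shift by an element of $G_{>c}$ can be absorbed into $h$.

**Lemma 6.** Let $g$ have type $(s,c)$ with $s\ge2$, let $I\subseteq\{c+1,\dots,c'\}$ be nonempty, and let $N\ge1$ be an integer. There are functions $g_1,\dots,g_N$ of type $(s-1,c')$, and functions $b_1,\dots,b_N:G\to[-1,1]$ independent of the coordinates in $I$, such that
$$\Big\|g-\frac1N\sum_{i=1}^Nb_ig_i\Big\|_1\le N^{-1/2}.$$

*Proof.* Let $\pi$ be the projection onto the coordinates in $I$. In the definition of $g$, substitute $h_s=a-\pi x$, with $a$ uniform in $G$. Since $A_l\pi=\pi$, the factors with $\omega=(0,\dots,0,1)$ have product
$$b_a(x)=\prod_lf_{\omega,l}\big(A_l(x-\pi x)+a\big),$$
which is independent of the coordinates in $I$.

Let $g_a$ be the average over $h_1,\dots,h_{s-1}$ of the product of the other factors. Its linear maps are the $A_l$ and the $A_l-\pi$, all of which are the identity on $G_{>c'}$. Absorbing the translation by $a$ into the functions $f_{\omega,l}$ shows that $g_a$ has type $(s-1,c')$.

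Thus $g=\mathbb E_ab_ag_a$. Sampling $N$ independent values of $a$ gives expected squared $L^2$ error at most $1/N$. ∎

Suppose the coordinates are split into $D$ consecutive blocks, so that $G=G_1\times\dots\times G_D$. A *grid* is a product $\ell_1\times\dots\times\ell_D$ of affine lines $\ell_j\subseteq G_j$. It is a flat of dimension $D$. We count $0$ and $n$ as block boundaries.

For a family of disjoint grids with union $\Omega$, write
$$\|\phi\|_\Omega=|G|^{-1}\sum_{x\in\Omega}|\phi(x)|.$$
For a block boundary $c$ and $x\in\Omega$, let $E_cg(x)$ be the average of $g$ over the points of the grid containing $x$ that agree with $x$ in the first $c$ coordinates.

**Proposition 7.** Let $1\le s\le k$, let $\lambda\ge500\cdot4^m$ be an integer, and put $X=2^\lambda$. Split the coordinates into $D\le X$ consecutive blocks, each of length at least $2^{\lambda^{3^{s-1}}-\lambda}$. Let $\mathcal G$ be a list of at most $X$ functions, where $g\in\mathcal G$ has type $(s,c(g))$ and $c(g)$ is a block boundary. Then there are disjoint grids, with union $\Omega$, such that
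$$|\Omega|\ge(1-1/X)|G|,\qquad\|g-E_{c(g)}g\|_\Omega\le1/X\quad(g\in\mathcal G).$$

*Proof.* We use induction on $s$. For $s=1$, any partition into grids works. Let $s\ge2$ and put
$$\delta=X^{-3},\qquad Y=2^{\lambda^3},\qquad e=Y/X.$$

*Step 1: removing the dependence on later blocks.* Let $c_j$ be the last coordinate of block $j$. For each $g\in\mathcal G$ and each block $j$ after $c(g)$, apply Lemma 6 with $I$ equal to that block and $N=X^6$. We obtain
$$\Big\|g-\frac1N\sum_ib_{j,i}\,g_{j,i}\Big\|_1\le\delta,\tag{3}$$
where $g_{j,i}$ has type $(s-1,c_j)$ and $b_{j,i}$ is independent of block $j$. Both depend on $g$. In all there are at most $X^8\le Y$ functions $g_{j,i}$.

Split each block into $e$ consecutive sub-blocks, each of length at least $2^{\lambda^{3^{s-1}}-\lambda^3}$. There are $De\le Y$ sub-blocks. Apply the induction hypothesis to the functions $g_{j,i}$, with $\lambda^3$ in place of $\lambda$.

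Grouping the resulting lines by block, we get disjoint sets $S=S_1\times\dots\times S_D$, where $S_j\subseteq G_j$ is a flat of dimension $e$. Their union $\Omega'$ has density at least $1-1/Y$. On each $S$ define
$$\tilde g_{j,i}(x_1,\dots,x_j)=\mathbb E_{w\in S_{j+1}\times\dots\times S_D}\ g_{j,i}(x_1,\dots,x_j,w).$$
The induction hypothesis says that
$$\|g_{j,i}-\tilde g_{j,i}\|_{\Omega'}\le1/Y\le\delta.\tag{4}$$

*Step 2: choosing the lines.* We subdivide each $S$, treating the blocks $j=1,\dots,D$ in order. Consider a current piece
$$T\times S_j\times\dots\times S_D,\qquad T=\ell_1\times\dots\times\ell_{j-1}.$$
For $y\in S_j$, the function $\tilde g_{j,i}(\cdot,y)$ on $T$ is an average of restrictions of $g_{j,i}$ to flats. So it lies in $K_m(T)$. By Theorem 4 with parameter $X^3$, this class has a $\delta$-net of size at most $2^H$, where
$$H=2^{450\cdot4^m\lambda^2}\le2^{0.9\lambda^3}.$$

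Colour $y\in S_j$ by listing a nearest net element to $\tilde g_{j,i}(\cdot,y)$ for every relevant $g$ and $i$. There are at most $2^{X^7H}$ colours. Remove disjoint monochromatic lines from $S_j$ until none remains. Since $e=2^{\lambda^3-\lambda}\ge20X^7H$, fact (B) shows that the proportion of $S_j$ left over is at most
$$2^{X^7H}\cdot3\cdot2^{-e/10}\le\delta .$$
Discard the leftover points. Each removed line $\ell_j$ gives a new piece $T\times\ell_j\times S_{j+1}\times\dots\times S_D$.

After $D$ rounds we have disjoint grids. Their union $\Omega\subseteq\Omega'$ has density at least $1-1/Y-D\delta\ge1-1/X$.

*Step 3: the error.* Let $P_j$ denote averaging along the $j$th line within each final grid. It is a contraction for $\|\cdot\|_\Omega$. Fix $g\in\mathcal G$ and a block $j$ after $c(g)$.

In a final grid, any $y,y'\in\ell_j$ received the same colour. Hence $\tilde g_{j,i}(\cdot,y)$ and $\tilde g_{j,i}(\cdot,y')$ are within $2\delta$ in $L^2(\ell_1\times\dots\times\ell_{j-1})$. These functions do not depend on the later blocks, so the later choices of lines do not affect this estimate. It follows that
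$$\|\tilde g_{j,i}-P_j\tilde g_{j,i}\|_\Omega\le2\delta .$$

Put $g^*=N^{-1}\sum_ib_{j,i}\,\tilde g_{j,i}$. Each $b_{j,i}$ is bounded by $1$ and independent of block $j$, so $\|g^*-P_jg^*\|_\Omega\le2\delta$. By (3) and (4), $\|g-g^*\|_\Omega\le2\delta$. Therefore
$$\|g-P_jg\|_\Omega\le6\delta .$$
Finally, $E_{c(g)}$ is the product of the $P_j$ over the blocks after $c(g)$. Telescoping gives $\|g-E_{c(g)}g\|_\Omega\le6D\delta\le1/X$. ∎

*Proof of Theorem 2.* Apply Proposition 7 with $s=k$ and $D=X$ to the single function $g=\mathcal D_kf$, which has type $(k,0)$. The function $E_0g$ is bounded by $1$ and is constant on each grid $S$. Hence
$$\|f\|_{U^k}^{2^k}=\langle f,g\rangle\le\frac2X+\frac1{|G|}\sum_{x\in\Omega}f(x)E_0g(x)\le\frac2X+\frac1{|G|}\sum_S\Big|\sum_{x\in S}f(x)\Big|.\qquad∎$$

**Corollary 8.** Let $k,\lambda,n$ be as in Theorem 2, and let $\sigma\ge0$. Suppose $A\subseteq\mathbb F^n$ has density $\alpha$, and has density at most $\alpha+\sigma$ on every flat of dimension $2^\lambda$. Then
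$$\|1_A-\alpha\|_{U^k}^{2^k}\le2\sigma+3\cdot2^{-\lambda}.$$

*Proof.* Apply Theorem 2 to $f=1_A-\alpha$, and put $a_S=q^{-n}\sum_{x\in S}f(x)$. The positive $a_S$ sum to at most $\sigma$. Since $f$ has mean zero, $|\sum_Sa_S|\le2^{-\lambda}$. So $\sum_S|a_S|\le2\sigma+2^{-\lambda}$. ∎

## 5. Proof of Theorem 1

Set
$$k=3t,\qquad Q=3^t,\qquad\eta=(6r)^{-Q},\qquad\theta=r^{-100^t},\qquad B=\theta^{-3}.$$
We have $5\theta\le\eta^{2^k}$, because $5(6r)^{24^t}\le r^{3+4\cdot24^t}\le r^{100^t}$. Also $B\ge500\cdot4^{2^k}$ and $3\cdot2^{-B}\le\theta$. Define the scales
$$\lambda_i=B^{3^{ki}},\qquad d_i=2^{\lambda_i}\qquad(i\ge0).$$
Corollary 8 applies with $\lambda=\lambda_i$ in any space of dimension at least $d_{i+1}$.

We show that $n=d_{B^t}$ suffices. This proves the theorem, since
$$\log\log\log n=kB^t\log3+\log\log B\le B^{2t}=r^{6t\cdot100^t}\le r^{2^{10t}}.$$

Give each nonzero vector of $\mathbb F^n$ the colour of its span, and colour $0$ arbitrarily. Let $\Psi$ be the set of nonzero vectors in $\mathbb F^t$ whose first nonzero entry is $1$. We call the position of that entry the *leading index*. Note that $|\Psi|\le Q$. It is enough to find linearly independent $x_1,\dots,x_t$ such that the vectors $\psi\cdot x=\sum_j\psi_jx_j$, for $\psi\in\Psi$, all have the same colour.

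We need the usual generalised von Neumann inequality, with an explicit order.

**Lemma 9.** For any functions $f_\phi:V\to[-1,1]$, indexed by $\phi\in\Psi$, and any $\psi\in\Psi$,
$$\Big|\mathbb E_{h\in V^t}\prod_{\phi\in\Psi}f_\phi(\phi\cdot h)\Big|\le\|f_\psi\|_{U^k}.$$

*Proof.* Let $j$ be the leading index of $\psi$. Every $\phi\in\Psi\setminus\{\psi\}$ satisfies one of the following equations, and $\psi$ satisfies none of them:

- $\phi_j=0$;
- $\phi_i=\mu\phi_j$, for some $i>j$ and $\mu\ne\psi_i$;
- $\phi_j=\mu\phi_i$, for some $i<j$ and $\mu\in\mathbb F$.

The three cases cover leading index greater than, equal to and less than $j$, respectively. There are at most $qt\le k$ equations. So there are $v_1,\dots,v_k\in\mathbb F^t$, possibly repeated, such that $\psi\cdot v_i=1$ for all $i$ and every other $\phi$ is orthogonal to some $v_i$.

Replace $h$ by $h+\sum_iv_i\otimes w_i$, with the $w_i$ independent and uniform in $V$. For each fixed $h$, apply (A) in the variables $w_i$. ∎

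### Choosing the scales

For subspaces $V\le W$ and a colour $a$, let $\Delta_a(W,V)$ be the largest density of colour $a$ on a coset of $V$ contained in $W$. By averaging, it cannot decrease when $V$ is replaced by a subspace.

**Lemma 10.** Let $i\ge0$ and $K\ge1$ be integers, and suppose $\dim W\ge d_{i+BK}$. There are $i'\ge i$ and $V\le W$, with $\dim V\ge d_{i'+K}$, such that
$$\Delta_a(W,V')\le\Delta_a(W,V)+\theta^2$$
for every colour $a$ and every $V'\le V$ of dimension at least $d_{i'}$.

*Proof.* For $0\le b\le B$, let $\Gamma(b)$ be the maximum of $\sum_a\Delta_a(W,V)$ over all $V\le W$ with $\dim V\ge d_{i+bK}$. This sequence is non-increasing and lies in $[0,r]$. Since $r/B\le\theta^2$, some $b<B$ has $\Gamma(b)\le\Gamma(b+1)+\theta^2$.

Take $i'=i+bK$, and let $V$ attain $\Gamma(b+1)$. On passing from $V$ to $V'$, no summand decreases and the sum increases by at most $\theta^2$. ∎

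Start from $V_0=\mathbb F^n$ and $i=0$, and apply Lemma 10 successively with $K=B^{t-1},B^{t-2},\dots,1$. We obtain subspaces $V_0\ge V_1\ge\dots\ge V_t=V$ and a final index $i$ with $\dim V\ge d_{i+1}$.

Choose a colour $a$ whose class $A$ has density at least $1/r$ in $V$. Put $\delta_j=\Delta_a(V_{j-1},V_j)$, and let $T_j\subseteq V_{j-1}$ be a coset of $V_j$ on which this density is attained. Since the indices never decrease, Lemma 10 gives the following for each $1\le j\le t$.

$(\ast)$ *If $V'\le V$ and $\dim V'\ge d_i$, then $A$ has density at most $\delta_j+\theta^2$ on every coset of $V'$ contained in $V_{j-1}$.*

Applied to $V$ itself, this gives $\delta_j\ge1/r-\theta^2$.

### Separated scales

For $z\in T_j$, let $\alpha(z)$ be the density of $A$ on $z+V$. Call $z$ *$j$-good* if $\alpha(z)\ge\delta_j-\theta$. By $(\ast)$, the function $\delta_j+\theta^2-\alpha(z)$ is non-negative on $T_j$, and its mean there is $\theta^2$. By Markov's inequality, all but at most a proportion $\theta$ of $T_j$ is $j$-good.

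Suppose $z$ is $j$-good. Then $\alpha(z)\ge1/(2r)$. By $(\ast)$, Corollary 8 applies on $z+V$ with $\sigma=2\theta$. It gives
$$\|1_A(z+\cdot)-\alpha(z)\|_{U^k(V)}\le(5\theta)^{1/2^k}\le\eta.\tag{5}$$

Choose $y_j\in T_j$ independently and uniformly. For $l>j$ we have $y_l\in V_{l-1}\le V_j$. So if $\psi\in\Psi$ has leading index $j$, then $\psi\cdot y$ is uniform on $T_j$. Since $Q\theta<1$, we can fix $y$ so that every $\psi\cdot y$ is $j$-good, where $j$ is the leading index of $\psi$.

### The common scale

Let $h$ be uniform in $V^t$, and put $x=y+h$. Replace the factors below by their means one at a time, using Lemma 9 and (5). This gives
$$\mathbb P(\psi\cdot x\in A\text{ for all }\psi\in\Psi)=\mathbb E_h\prod_{\psi\in\Psi}1_A(\psi\cdot y+\psi\cdot h)\ge(2r)^{-Q}-Q\eta .$$

If $x_1,\dots,x_t$ are linearly dependent, then $\psi\cdot x=0$ for some $\psi\in\Psi$. Each $\psi\cdot x$ is uniform on a coset of $V$, so this has probability at most $Q/|V|\le Q\eta$.

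Since $2Q<3^Q$, we have $2Q\eta<(2r)^{-Q}$. Some choice of $h$ therefore gives linearly independent $x_1,\dots,x_t$ with every $\psi\cdot x$ in $A$. Their span is a monochromatic $t$-dimensional subspace. ∎

**Remark.** Apart from numerical constants, the hypothesis $q\le3$ is used only in fact (B).

## References

1. B. Barber, *The Namer–Claimer game*, arXiv preprint, August 2018.
2. A. Bhattacharyya and S. Gopi, *Lower bounds for constant query affine-invariant LCCs and LTCs*, Computational Complexity Conference, 2016.
3. J. Chapman and S. Prendiville, *On the Ramsey number of the Brauer configuration*, arXiv:1904.07567.
4. J. S. Ellenberg and D. Gijswijt, *On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression*, Ann. of Math. 185 (2017), 339–343.
5. B. Frederickson and L. Yepremyan, *Vector space Ramsey numbers and weakly Sidorenko affine configurations*, arXiv:2308.13489.
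6. W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001), 465–588.
7. W. T. Gowers and L. Milićević, *An inverse theorem for Freiman multi-homomorphisms*, arXiv preprint, 2020.
8. R. L. Graham, K. Leeb and B. L. Rothschild, *Ramsey's theorem for a class of categories*, Adv. Math. 8 (1972), 417–433.
9. Z. Hunter and C. Pohoata, *On off-diagonal Ramsey numbers for vector spaces over $\mathbb F_2$*, arXiv preprint, 2023.
10. *Multicolor vector space Ramsey numbers over the binary field*, arXiv:2607.17263.
11. T. Sanders, *Bootstrapping partition regularity of linear systems*, arXiv:1904.07581.
12. S. Shelah, *Primitive recursive bounds for van der Waerden numbers*, J. Amer. Math. Soc. 1 (1988), 683–697.
13. I. D. Shkredov, *Fourier analysis in combinatorial number theory*, Russian Math. Surveys 65 (2010).
14. T. Tao, *A quantitative ergodic theory proof of Szemerédi's theorem*, Electron. J. Combin. 13 (2006), R99.
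15. T. Tao and T. Ziegler, *The inverse conjecture for the Gowers norm over finite fields in low characteristic*, Ann. Comb. 16 (2012), 121–188.
16. A. D. Taylor, *Bounds for the disjoint unions theorem*, J. Combin. Theory Ser. A 30 (1981), 339–344.
17. L. Trevisan, M. Tulsiani and S. Vadhan, *Regularity, boosting, and efficiently simulating every high-entropy distribution*, IEEE Conference on Computational Complexity, 2009.
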